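\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}

\title{Square-integrable stationary densities\\ without Diophantine conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a simple real Lie group, every probability measure weakly close to an absolutely continuous one, with support in a given compact set, has a Furstenberg measure with square-integrable density. No arithmetic condition is needed. The same proof shows that self-similar measures in dimension at least three, with arbitrary dense rotations and ratios close to $1$, have square-integrable densities. It also shows that the integrated density of states of the Anderson--Bernoulli model is $C^1$ in the bulk for every small coupling.
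\end{abstract}

\section{Introduction}

Let $G$ be a connected, noncompact, simple linear Lie group, $X=G/P$ its flag variety, and $m$ the probability measure on $X$ invariant under a maximal compact subgroup. A measure $\nu$ on $X$ is stationary for a probability measure $\mu$ on $G$ if $\mu*\nu=\nu$. Here is our main result.

\begin{theorem}\label{main}
Let $\Omega\subset G$ be compact and let $\mu_\infty$ be an absolutely continuous probability measure on $\Omega$. In the space of probability measures on $\Omega$, with the weak topology, $\mu_\infty$ has a neighborhood $\mathcal U$ with the following property. Every $\mu\in\mathcal U$ has a unique stationary probability measure on $X$, this measure has a density $\varphi_\mu\in L^2(m)$, and the map $\mu\mapsto\varphi_\mu$ is continuous from $\mathcal U$ to $L^2(m)$.
\end{theorem}

The point is that $\mathcal U$ contains finitely supported measures with arbitrary arithmetic properties. A version with unbounded supports, Theorem~\ref{stable}, gives the following. It applies for instance to the uniform measure on $\{e^{\pm tZ_1},e^{\pm tZ_2}\}$, when $Z_1$ and $Z_2$ generate the Lie algebra $\g$ of $G$.

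\begin{corollary}\label{small}
Let $Z$ be a bounded centered random element of $\g$ whose support generates $\g$. For every sufficiently small $t>0$, the stationary measure of the law of $e^{tZ}$ has a density in $L^2(m)$.
\end{corollary}

De Saxc\'e \cite{dS1} used his product theorem \cite{dS2} to flatten measures of positive dimension, and deduced that dense Borel subgroups of $G$ have zero or full Hausdorff dimension. That theorem has no arithmetic hypothesis. To apply such methods to a finitely supported measure, however, one must first know that words of length $n$ do not accumulate at exponentially small scales. This is why algebraic entries are assumed in the spectral gap theorems of \cite{BG,BdS,BISG}.

The same obstacle appears for stationary measures. B\'ar\'any, Pollicott and Simon \cite{BPS} obtained absolute continuity for almost every parameter in some families of finitely supported measures. Bourgain \cite{B1} constructed examples with smooth density, and his work was extended in \cite{BQ2,BISG,Le,Ko}. Those results need algebraic entries or a Diophantine condition, and Kittle's criterion \cite{Ki} needs exponential separation.

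Our proof also applies to similarities. Lindenstrauss and Varj\'u \cite{LV} showed that self-similar measures in dimension $d\geq3$ with ratios close to $1$ are absolutely continuous, provided the rotation parts have a spectral gap. Kittle and Kogler \cite{KK} obtained absolute continuity under a separation condition instead. We remove both assumptions.

\begin{theorem}\label{selfsimilar}
Let $d\geq3$, let $U_1,\dots,U_k$ generate a dense subgroup of $SO(d)$, and let $(p_1,\dots,p_k)$ be a probability vector with positive entries. There is $r_0<1$ such that, for all $r_i\in(r_0,1)$ and $b_i\in\R^d$ for which the maps $x\mapsto r_iU_ix+b_i$ have no common fixed point, the self-similar measure of these maps with weights $p_i$ has a density in $L^2(\R^d)$.
\end{theorem}

A third application concerns the operator
$$(\mathcal H u)_k=u_{k+1}+u_{k-1}+\lambda V_ku_k$$
on $\ell^2(\mathbb Z)$, where the $V_k$ are independent, identically distributed, bounded and nonconstant. Its integrated density of states $\cN_\lambda$ is H\"older continuous; see \cite{CKM}. For $V_k=\pm1$ and energies away from $0$ and $\pm2$, Bourgain \cite{B2} showed that the H\"older exponent tends to $1$ as $\lambda\to0$. He proved smoothness for a class of small algebraic $\lambda$ in \cite{B3}, and recorded in \cite{B4} the expectation that $\cN_\lambda$ is Lipschitz, and increasingly smooth, for all small $\lambda$. We prove the Lipschitz part of this in the bulk of the spectrum.

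\begin{theorem}\label{anderson}
For every compact interval $I\subset(-2,2)$ there is $\lambda_0>0$ such that $\cN_\lambda$ is of class $C^1$ on $I$ for all $0<\lambda<\lambda_0$.
\end{theorem}

Noncommutativity is essential to these statements. Any compactly supported law of maps $x\mapsto x/2+b$ of the line can be approximated by one in which $b$ takes finitely many values in $2^{-N}\mathbb Z$. For generic weights, the Fourier transform of the stationary measure then takes the same nonzero value at all frequencies $2\pi2^{N+l}$, $l\geq 0$. So the analogue of Theorem~\ref{main} fails for the affine group of the line. We also note two limits of our results: we do not prove a spectral gap, and our densities are not shown to be smooth.

\paragraph{}
A spectral gap would say that the walk damps oscillations of frequency $R$ at a rate independent of $R$. We obtain only the rate $C/\log R$, for bounded functions, but with $C$ as large as we like when $\mu$ is close to $\mu_\infty$. In $n$ steps the walk creates frequencies at most $e^{O(n)}$, so this rate gains a large constant factor each time $n$ doubles. That turns out to be enough.

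To get the rate, we replace an almost invariant function of frequency $R$ by one of frequency about $\sqrt R$, using the map $w\mapsto w\otimes\bar w/|w|$ on wave packets. This costs a factor $2$ in the Dirichlet form, and any larger factor would be too much. The Dirichlet form is weighted by the stationary density, which is not yet known to be regular, so regularity and damping are proved together by induction.

Passing between scales $R^{-1}$ and $R^{-1/2}$ through the Lie bracket is the idea of the Solovay--Kitaev algorithm \cite{DN}. Rates of the form $(\log R)^{-A}$ on compact groups are due to Varj\'u \cite{V}, after work of Dolgopyat \cite{D}. Jin and Sahlsten \cite{JS} recently used them to study projections of self-similar measures without a spectral gap. Localization at scale $\sqrt R$ in the dual of a Lie algebra is familiar from the orbit method; see \cite{NV}.

\paragraph{}
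Section~\ref{sec:halving} contains the construction that lowers frequencies and the resulting Poincar\'e inequality. In Section~\ref{sec:step} we turn this into an estimate for the Markov operator on $L^2(X)$. Section~\ref{sec:densities} carries out the induction and proves the statements above.

\section{From frequency $R$ to frequency $\sqrt R$}\label{sec:halving}

If $\rho$ is a measure on a group and $f$ is a function on a space where the group acts, we write
$$Q_\rho f(x)=\int f(gx)\,d\rho(g),\qquad\text{so that}\quad Q_\rho Q_\theta=Q_{\theta*\rho}.$$

In this section, $L$ is a connected Lie group with Lie algebra $\lf$, and $H$ is a closed connected normal subgroup whose Lie algebra satisfies
\begin{equation}\label{perfect}
\h=[\lf,\lf]=[\h,\h].
\end{equation}
We fix a Euclidean norm on $\lf$, the associated left-invariant distance $d$, and a \emph{right} Haar measure on $L$. A \emph{bump} is a probability measure on $H$ with smooth density, supported in the unit ball.

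Functions take values in separable complex Hilbert spaces. We put $\partial_Zf(x)=\frac{d}{dt}f(xe^{tZ})|_{t=0}$, and write $\nabla f$ and $\nabla_\h f$ for the gradients along $\lf$ and along $\h$. All functions on $L$ in this section lie in $W^{1,2}$ and are supported in a fixed compact set, on which implied constants may depend.

\subsection{Splittings}

\begin{definition}
Let $\tau$ be a probability measure on $L$. A pair of functions $(f^\flat,f^\sharp)$ is a \emph{$\tau$-splitting} of $f$ if, for all $x,y\in L$ and every bump $\theta$,
\begin{align}
|f^\flat(x)|^2+|f^\sharp(x)|^2&=\int|f(xh)|^2\,d\tau(h),\label{S1}\\
|f^\flat(x)-f^\flat(y)|^2+\tfrac12|f^\sharp(x)-f^\sharp(y)|^2&\leq\int|f(xh)-f(yh)|^2\,d\tau(h),\label{S2}\\
\|Q_\theta f^\flat\|_2&\leq\|Q_\theta f\|_2.\label{S3}
\end{align}
The splitting has \emph{radius} $r$ if $\tau$ is supported within distance $r$ of the identity.
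\end{definition}

In the next lemma the top frequencies of $f$ are moved into $f^\sharp$, which has a much smaller gradient but still oscillates.

\begin{lemma}\label{onestep}
Let $R$ be large, $\|f\|_2\leq1$ and $\|\nabla_\h f\|_2\leq R$. Then $f$ has a splitting of radius $R^{-1/3}$ such that, for every bump $\theta$,
$$\|\nabla_\h f^\flat\|_2\leq\frac R2,\qquad \|\nabla f^\sharp\|_2\ll(\log R)^2\sqrt R,\qquad \|Q_\theta f^\sharp\|_2\ll_\theta\frac1{\log R}.$$
\end{lemma}

\begin{proof}
For $w$ in a Hilbert space, let $\sigma(w)=w\otimes\bar w/|w|$, with $\sigma(0)=0$. Then $|\sigma(w)|=|w|$, $\sigma(e^{it}w)=\sigma(w)$, and
$$\langle\sigma(w),\sigma(w')\rangle=\frac{|\langle w,w'\rangle|^2}{|w||w'|}\geq2|\langle w,w'\rangle|-|w||w'|.$$
It follows that
\begin{equation}\label{sigma}
|\sigma(w)-\sigma(w')|^2\leq2|w-w'|^2.
\end{equation}

For a function of $(x,Y)\in L\times\lf$, let $\partial_Z$ act on $x$, and let $D_Z$ be the derivative in $Y$ in the direction $Z$. The series for $\Ad(e^{-Y})$ and for the differential of $\exp$ give, for $|Y|\leq1$ and $|Z|=1$,
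\begin{align}
\partial_Z[v(xe^Y)]&=(\partial_{Z+W_1}v)(xe^Y),\label{d1}\\
\partial_Z[v(xe^Y)]&=D_Z[v(xe^Y)]+(\partial_{\frac12[Z,Y]+W_2}v)(xe^Y),\label{d2}
\end{align}
where $W_1,W_2\in\h$, $|W_1|\ll|Y|$ and $|W_2|\ll|Y|^2$.

Fix a smooth real function $\psi$ supported in the unit ball of $\lf$, with $\int\psi^2=1$, and put $\psi_r(Y)=r^{-\dim\lf/2}\psi(Y/r)$. Set
$$B=\log R,\qquad r=R^{-1/2},\qquad z=Br,\qquad s=B^2r.$$

\smallskip\noindent\underline{A}. \emph{Wave packets.} For $\zeta\in\lf^*$, let $|\zeta|$ denote the norm of the \emph{restriction of $\zeta$ to $\h$}. Define
$$f_\zeta(x)=\int\psi_r(Y)e^{-i\zeta(Y)}f(xe^Y)\,dY,\qquad a_\zeta=\|f_\zeta\|_2,\qquad b_\zeta=\|(\nabla-i\zeta)f_\zeta\|_2,$$
and normalize $d\zeta$ so that Plancherel's formula holds. By \eqref{d2} and an integration by parts, $(\partial_Z-i\zeta(Z))f_\zeta(x)$ is the Fourier transform of a function of $Y$ bounded by
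$$|D_Z\psi_r(Y)||f(xe^Y)|+O(r)|\psi_r(Y)||\nabla_\h f(xe^Y)|.$$
Hence $\int b_\zeta^2\,d\zeta\ll r^{-2}+r^2R^2$. By \eqref{d1} we also have $\int\|\nabla_\h f_\zeta\|_2^2\,d\zeta\ll R^2$. Therefore
\begin{equation}\label{ab}
\int a_\zeta^2\,d\zeta\leq1,\qquad\int b_\zeta^2\,d\zeta\ll R,\qquad\int|\zeta|^2a_\zeta^2\,d\zeta\ll R^2.
\end{equation}

\smallskip\noindent\underline{B}. \emph{The splitting.} Let $u_\zeta(x)$ be the square-integrable function $Y\mapsto\psi_s(Y)f_\zeta(xe^Y)$ on $\lf$. Define, with values in direct integrals over $\zeta$,
$$f^\flat=(u_\zeta)_{|\zeta|\leq R/4},\qquad f^\sharp=(\sigma(u_\zeta))_{|\zeta|>R/4}.$$
Let $\tau$ be the law of $e^Ye^{Y'}$, where $Y$ and $Y'$ are independent with densities $\psi_s^2$ and $\psi_r^2$. Plancherel's formula and \eqref{sigma} give \eqref{S1} and \eqref{S2}. The map $f\mapsto(u_\zeta)_\zeta$ is a linear isometry on $L^2$ commuting with left translations, which gives \eqref{S3}.

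By \eqref{d1},
$$\|(\nabla-i\zeta)u_\zeta\|_2\ll b_\zeta+s|\zeta|a_\zeta.$$
By \eqref{ab}, the right side has norm $O(B^2\sqrt R)$ in $L^2(d\zeta)$. Thus $\|\nabla_\h f^\flat\|_2\leq R/4+O(B^2\sqrt R)\leq R/2$. Since $\sigma$ ignores phases, \eqref{sigma} gives $|\nabla\sigma(u_\zeta)|\leq\sqrt2\,|(\nabla-i\zeta)u_\zeta|$, and the bound on $\nabla f^\sharp$ follows.

\smallskip\noindent\underline{C}. \emph{Oscillation of $f^\sharp$.} Fix $\zeta$ with $|\zeta|>R/4$. The unitary operators
$$U_Zw(Y)=e^{\frac i2\zeta([Z,Y])}w(Y+Z)$$
satisfy the Weyl relations $U_ZU_{Z'}=e^{-\frac i2\zeta([Z,Z'])}U_{Z+Z'}$. The group $t\mapsto U_{tZ}$ has generator $A_Z=D_Z+\frac i2\zeta([Z,Y])$. For $|Z|=1$, \eqref{d2} gives
$$\|\partial_Zu_\zeta-A_Zu_\zeta\|_2\ll e_\zeta:=a_\zeta/s+sb_\zeta+s^2|\zeta|a_\zeta.$$
Integrating the derivative of $t\mapsto U_{-tZ}u_\zeta(\cdot\,e^{tZ})$, we get, for every $Z$,
\begin{equation}\label{duhamel}
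\|u_\zeta(\cdot\,e^Z)-U_Zu_\zeta\|_2\ll|Z|e_\zeta.
\end{equation}

Since $\h=[\h,\h]$, there are unit vectors $Z_1,Z_2\in\h$ with $|\zeta([Z_1,Z_2])|\gg R$. The Stone--von Neumann theorem and Moyal's identity \cite[Chapter~1]{F} give, for every $w$,
$$\int_{\R^2}|\langle U_{t_1Z_1+t_2Z_2}w,w\rangle|^2\,dt_1dt_2\leq\frac{2\pi|w|^4}{|\zeta([Z_1,Z_2])|}.$$
Let $Z=t_1Z_1+t_2Z_2$ with $(t_1,t_2)$ uniform in $[0,z]^2$, and let $Z'$ be an independent copy. Then
$$|\E\,\sigma(U_Zw)|^2=\frac{\E\,|\langle U_{Z-Z'}w,w\rangle|^2}{|w|^2}\ll\frac{|w|^2}{z^2R}=\frac{|w|^2}{B^2}.$$
Together with \eqref{sigma} and \eqref{duhamel}, this shows that $v=\sigma(u_\zeta)$ satisfies
$$\|\E\,v(\cdot\,e^Z)\|_2\ll a_\zeta/B+ze_\zeta.$$
On the other hand $xe^Z=e^{\Ad(x)Z}x$, where $\Ad(x)Z\in\h$ has norm $O(z)$. As $\theta$ is smooth,
$$\|Q_\theta v-Q_\theta[v(\cdot\,e^Z)]\|_2\ll_\theta za_\zeta.$$
Hence $\|Q_\theta\sigma(u_\zeta)\|_2\ll_\theta a_\zeta/B+ze_\zeta$. By \eqref{ab}, the norm of $ze_\zeta$ in $L^2(d\zeta)$ is $O(1/B+B^5/\sqrt R)$, which proves the last bound.
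\end{proof}

\begin{lemma}\label{round}
Let $R\geq R_1$, with $R_1$ large, and suppose $\|f\|_2\leq1$ and $\|\nabla_\h f\|_2\leq R$. Then $f$ has a splitting of radius $O(R_1^{-1/3})$ such that, for every bump $\theta$,
$$\|\nabla_\h f^\flat\|_2\leq R_1,\qquad\|\nabla f^\sharp\|_2\ll(\log R)^2\sqrt R,\qquad\|Q_\theta f^\sharp\|_2^2\ll_\theta\frac1{\log R_1}.$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{onestep} repeatedly to the flat part, with parameters $R'=R,R/2,R/4,\dots$, as long as $R'>R_1$. Suppose a step uses the measure $\tau'$. We replace the sharp part $v$ accumulated so far by the $L^2(\tau')$-valued function $x\mapsto(h\mapsto v(xh))$, and take its direct sum with the new sharp part. This preserves \eqref{S1}--\eqref{S3}, with $\tau'*\tau$ in place of $\tau$. The replacement leaves $\|Q_\theta v\|_2$ unchanged and multiplies $\|\nabla v\|_2$ by at most $1+O(R'^{-1/3})$. It remains to sum $R'^{-1/3}$, $(\log R')^4R'$ and $(\log R')^{-2}$ over the steps.
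\end{proof}

\subsection{A Poincar\'e inequality with logarithmic loss}

Call a probability measure $\rho$ on $L$ \emph{$H$-continuous} if $\delta_h*\rho\to\rho$ in total variation as $h\to1$ in $H$. Given a probability measure $\rho$ and a function $\eta\geq0$ on $L$, put
\begin{align*}
\cM(f)&=\int(Q_\rho|f|^2)\,\eta,\\
\cE(f)&=\int\big(Q_\rho|f|^2-|Q_\rho f|^2\big)\,\eta=\frac12\iiint|f(gx)-f(g'x)|^2\,d\rho(g)\,d\rho(g')\,\eta(x)\,dx.
\end{align*}

\begin{proposition}\label{poincare}
Let $\Omega\subset L$ be compact, $C_*\geq1$ and $\epsilon>0$. Let $\rho_j$ be probability measures on $\Omega$ converging weakly to an $H$-continuous measure $\rho_\infty$. There are a bump $\theta$ and positive numbers $\kappa,R_*,j_*$ with the following property.

Let $\rho=\rho_j$ with $j\geq j_*$, and let $R\geq R_*$. Let $\eta\geq0$ be supported in $\Omega$, with
\begin{equation}\label{eta}
\|\eta\|_2\leq C_*,\qquad\|\eta(\cdot\,h)-\eta\|_1\leq C_*|\log d(h,1)|^{-2}\quad\text{for }d(h,1)\leq\tfrac12.
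\end{equation}
If $f$ is supported in $\Omega$ and satisfies $|f|\leq1$, $\|\nabla f\|_2\leq R$ and $\|Q_\theta f\|_2\leq\kappa$, then
$$\cM(f)\leq\epsilon\,\big(1+\cE(f)\log R\big).$$
\end{proposition}

\begin{proof}
It is enough to prove this up to a factor depending on $\Omega$ and $C_*$. Normalize the Haar measure so that $\Omega$ has measure at most $1$. The radii of the splittings below have sum less than $1$, so all supports stay in a fixed compact set.

Suppose $|v|\leq1$, and let $(v^\flat,v^\sharp)$ be a splitting of radius $O(R_1^{-1/3})$. By \eqref{S1}, \eqref{S2} and \eqref{eta}, the direct sum $v'=v^\flat\oplus v^\sharp$ satisfies $|v'|\leq1$, $\|v'\|_2=\|v\|_2$, and
\begin{equation}\label{transfer}
\cM(v')=\cM(v)+O\big((\log R_1)^{-2}\big),\qquad\cE(v')\leq2\,\cE(v)+O\big((\log R_1)^{-2}\big).
\end{equation}

We make the following choices, in order.
\begin{itemize}
\item A bump $\theta_1$ with $\|\theta_1*\rho_\infty-\rho_\infty\|\leq\epsilon$.
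\item A number $R_1$ so large that Lemma~\ref{round} gives $\|Q_{\theta_1}f^\sharp\|_2\leq\epsilon$, and that the errors in \eqref{transfer} are at most $\epsilon$.
\item A bump $\theta$ supported so close to the identity that $\|v-Q_\theta v\|_2\leq\epsilon$ whenever $\|\nabla_\h v\|_2\leq R_1$.
\item A number $S_*$, large in terms of all the above. We put $R_*=e^{S_*}$ and $\kappa=\epsilon$.
\end{itemize}

Let $S_0=\log R$ and $S_{k+1}=\frac12S_k+3\log S_k$, and let $\ell$ be the first index with $S_\ell\leq S_*$. The product of the ratios $2S_{k+1}/S_k$ over $k<\ell$ is bounded, so $S_k\asymp2^{\ell-k}S_*$ for $k\leq\ell$. Put $f_0=f$ and $f_{k+1}=f_k^\flat\oplus f_k^\sharp$, using Lemma~\ref{round} with the parameters $e^{S_k}$ and $e^{S_k/2}$. Then $\|\nabla_\h f_k\|_2\leq e^{S_k}$ for all $k\leq \ell$. From \eqref{transfer} and \eqref{S3} we get
\begin{align*}
|\cM(f_\ell)-\cM(f)|&\ll\textstyle\sum_kS_k^{-2}\ll S_*^{-2},\\
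\cE(f_\ell)&\ll2^\ell\cE(f)+\textstyle\sum_k2^{\ell-k}S_k^{-2}\ll S_*^{-1}\cE(f)\log R+S_*^{-2},\\
\|Q_\theta f_\ell\|_2^2&\leq\epsilon^2+O_\theta(S_*^{-1})\leq2\epsilon^2.
\end{align*}

Split $f_\ell$ once more, with the parameters $e^{S_*}$ and $R_1$, and call the result $v=v^\flat\oplus v^\sharp$. By the choice of $\theta$,
$$\|v^\flat\|_2\leq\|Q_\theta v^\flat\|_2+\epsilon\ll\epsilon.$$
By the choices of $\theta_1$ and $R_1$,
$$\|Q_{\rho_\infty}v^\sharp\|_2\leq\|Q_{\rho_\infty}Q_{\theta_1}v^\sharp\|_2+O(\epsilon)\ll\epsilon.$$
The map $g\mapsto v^\sharp(g\,\cdot)$ from $\Omega$ to $L^2$ has Lipschitz constant $O(e^{S_*})$, a bound independent of $f$ and $R$. Since $\rho_j\to\rho_\infty$ in the Wasserstein distance, we can choose $j_*$ so that $\|Q_\rho v^\sharp-Q_{\rho_\infty}v^\sharp\|_2\leq\epsilon$. Thus $\|Q_\rho v\|_2\ll\epsilon$, and
$$\cM(v)=\cE(v)+\int|Q_\rho v|^2\eta\leq\cE(v)+C_*\|Q_\rho v\|_2\leq\cE(v)+O(\epsilon).$$
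A last use of \eqref{transfer} gives $\cM(f_\ell)\leq2\cE(f_\ell)+O(\epsilon)$. The proposition follows, as we may take $S_*\geq1/\epsilon$.
\end{proof}

\section{Contraction at high frequency}\label{sec:step}

Let $K$ be a maximal compact subgroup of $G$ and $P=MAN$ a minimal parabolic subgroup, with $M=K\cap P$. Let $o\in X$ be the point fixed by $P$. We work in one of two settings.
\begin{itemize}
\item[(F)] $L=H=G$.
\item[(S)] $G=SO^\circ(d+1,1)$ with $d\geq3$, acting conformally on $X=\R^d\cup\{\infty\}$, and $o=0$. The groups $L$ and $H$ consist of the orientation-preserving similarities and isometries of $\R^d$, respectively.
\end{itemize}
In both cases \eqref{perfect} holds, and the orbit $Ho=Lo$ is open and of full measure in $X$.

Let $\|g\|$ be the operator norm of $\Ad g$ for the $K$-invariant norm given by the Cartan involution, and let $G_t=\{g:\|g\|\leq e^t\}$. We fix probability measures $\mu_j$ on $L$ such that
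\begin{equation}\label{hyp}
\mu_j\to\mu_\infty\text{ weakly},\qquad\mu_\infty\text{ is $H$-continuous},\qquad\sup_j\int\|g\|^s\,d\mu_j<\infty\ \text{ for all }s.
\end{equation}
We write $\mu=\mu_j$ and $Q=Q_\mu$, and let $T$ be the adjoint of $Q$ on $L^2(m)$. Then $\varphi_n=T^n1$ is the density of $\mu^{*n}*m$. For functions on $X$, put
$$\Pi f=f-\int f\,dm,\qquad\|f\|_{[t]}=\|f\|_2+e^{-t}\|f\|_\Lip,$$
where $\|f\|_\Lip$ is the sum of the supremum norm and the Lipschitz constant, for a $K$-invariant Riemannian metric.

The first two derivatives of $g:X\to X$ are bounded by a constant times a power of $\|g\|$. So \eqref{hyp} provides $c\geq1$, independent of $j$, such that $Q^n$ and $T^n$ have norm at most $e^{cn}$ on Lipschitz functions, and
\begin{equation}\label{tail}
\int_{G\setminus G_{cn}}\|f\circ g\|_2\,d\mu^{*i}(g)\leq e^{-n}\|f\|_2\qquad(0\leq i\leq n).
\end{equation}
In this section, the constants in exponents $O(n)$ depend only on $G$ and on the moments in \eqref{hyp}.

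\subsection{Lifting functions to $G$}

Proposition~\ref{poincare} concerns bounded functions. To reduce to that case, we attach to a function on $X$ a Hilbert-valued function whose norm is a local quadratic mean. This must be done almost equivariantly, and for that we use F\o lner pairs in $P$, a notion from \cite{CGP}. We denote by $dp$ and $|\cdot|$ a left Haar measure on $P$.

\begin{lemma}\label{folner}
For $t\geq1$ there are compact sets $F\subset F'\subset P\cap G_{O(t)}$, with $MF'=F'$ and $1\ll|F'|\ll|F|$, and a smooth function $\chi:G\to[0,1]$ such that
$$\chi=1\text{ on }G_tF,\qquad\supp\chi\subset KF',\qquad|\chi(gx)-\chi(x)|\ll d(g,1).$$
The implied constants depend only on $G$.
\end{lemma}

\begin{proof}
Let $A_t$ be the ball of radius $t$ in $A$, and $N_1$ a compact neighborhood of $1$ in $N$. Fix $Y_0$ in the open Weyl chamber and a large constant $C$. Put $N'=e^{CtY_0}N_1e^{-CtY_0}$ and $F=MA_tN'$.

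An element of $G_{t+1}$ has Iwasawa decomposition $ka_0n_0$ with $a_0\in A_{O(t)}$ and $n_0\in G_{O(t)}$. For $la_1n_1\in F$,
$$a_0n_0\cdot la_1n_1=l\,(a_0a_1)\,n_0'n_1,\qquad n_0'=(la_1)^{-1}n_0\,la_1\in N\cap G_{O(t)}.$$
These constants do not depend on $C$, so $n_0'\in N'$ if $C$ is large. Hence $G_{t+1}F\subset KF'$ with $F'=MA_{O(t)}N'N'$. The left Haar measure of $P$ is the product measure in the coordinates $MAN$, and $N'N'$ and $N'$ have the same ratio of measures as $N_1N_1$ and $N_1$. So $|F'|\ll|F|$. For $\chi$, convolve the indicator function of $G_{t+1/2}F$ on the left with a fixed smooth probability density supported in $G_{1/2}$.
\end{proof}

Given $n\geq1$, apply the lemma with $t=cn$. Fix a compact neighborhood $X_0\subset Ho$ of $o$. Let $m'$ be a probability measure on $X$, with a smooth density of $C^1$ norm $e^{O(n)}$, supported so close to $o$ that
\begin{equation}\label{X0}
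p\xi\in X_0\qquad\text{for all }\xi\in\supp m'\text{ and }p\in P\cap G_{2cn}F'.
\end{equation}
For a Lipschitz function $f$ on $X$, define
$$\hat f:G\to L^2\big(P\times X,\,|F|^{-1}dp\,dm'\big),\qquad\hat f(x)(p,\xi)=\chi(xp)f(xp\xi).$$
We have $\hat f(xp_0)(p,\xi)=\hat f(x)(p_0p,\xi)$ for $p_0\in P$. Call functions on $G$ with this property \emph{equivariant}. The operators $Q_\rho$ preserve equivariance. If $v$ is equivariant, then $|v|$ is a function on $X$, and $\|v\|_2$ will denote its norm in $L^2(m)$.

\begin{lemma}\label{lift}
There is $C_0\geq1$, depending only on $G$, such that:
\begin{enumerate}
\item $\|\hat f\|_2\leq C_0\|f\|_2$;
\item $\|Q^nf\|_2\leq\|Q^n\hat f\|_2+e^{-n}\|f\|_2$;
\item $\||\hat f|^2\|_\Lip\leq e^{O(n)}\|f\|_2^2$;
\item $|\hat f(gx)-\hat f(x)|\ll\|f\|_\Lip\,d(g,1)$ for all $g,x\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $y\in X$ we have $\int_K|f(ky)|^2dk=\|f\|_2^2$. Since $\chi(kp)$ vanishes unless $p\in F'$, this gives the first assertion.

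For $k\in K$ and $p\in F$, we have $\chi(gkp)=1$ when $g\in G_{cn}$. So $(Q^n\hat f)(k)(p,\xi)$ differs from $Q^nf(kp\xi)$ by at most $\int_{G\setminus G_{cn}}|f(gkp\xi)|\,d\mu^{*n}(g)$. Taking $L^2$ norms over $K\times F\times X$ and using \eqref{tail} gives the second assertion.

For each $x$, the set of $p$ with $xp\in\supp\chi$ has measure at most $|F'|$. This and the Lipschitz bound on $\chi$ give the fourth assertion. Finally,
$$|\hat f(x)|^2=\frac1{|F|}\int\chi(xp)^2\Big(\int|f|^2\,d(xp)_*m'\Big)dp.$$
For $x\in K$ and $p\in F'$, the density of $(xp)_*m'$ and its derivative in $x$ are bounded by $e^{O(n)}$. This gives the third assertion.
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{step}
Let $\delta=\min\{\frac1{32},\frac1{2C_0+6}\}$. There is $D_1\geq1$ such that, for all $D_2\geq1$ and $C_1\geq1$, there are $n_*$ and $j_*$ with the following property. Let $n\geq n_*$ and $j\geq j_*$, and assume that
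\begin{align}
\|\varphi_{i+1}-\varphi_i\|_2&\leq C_1(i+1)^{-4}&&\text{for }0\leq i<n,\tag{A$_n$}\\
\|\Pi Q^nf\|_2&\leq\delta^2\|f\|_{[D_1n]}&&\text{for all Lipschitz }f.\tag{B$_n$}
\end{align}
Then
\begin{equation}
\|\Pi Q^nf\|_2\leq\delta\|f\|_{[D_2n]}\qquad\text{for all Lipschitz }f.\tag{C$_n$}
\end{equation}
\end{proposition}

\begin{proof}
Let $\|f\|_{[D_2n]}\leq1$. We cut $f$ into a low-frequency part, a part with large local mean, and a bounded oscillating part.

\smallskip\noindent\underline{A}. \emph{Low frequencies.} Let $c_1$ be a constant, to be fixed in Step~D independently of $D_1$, $D_2$ and $C_1$. Let $\beta$ be a smooth probability density on $K$, supported within $e^{-c_1n}$ of the identity, with $C^1$ norm $e^{O(c_1n)}$. Put $f_0=Q_\beta f$ and $f_1=f-f_0$. Then $\|f_0\|_2\leq1$ and $\|f_0\|_\Lip\leq e^{O(c_1n)}$. If $D_1$ is large in terms of $c_1$, then (B$_n$) gives
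\begin{equation}\label{low}
\|\Pi Q^nf_0\|_2\leq2\delta^2.
\end{equation}
Also $\|f_1\|_2\leq2$ and $\|f_1\|_\Lip\leq2e^{D_2n}$, and for every Lipschitz function $w$,
\begin{equation}\label{osc}
\Big|\int f_1w\,dm\Big|\ll e^{-c_1n}\|w\|_\Lip.
\end{equation}

\smallskip\noindent\underline{B}. \emph{Peaks.} Let $\Phi=|\hat f_1|$, so that $\|\Phi\|_2\leq2C_0$. For $\Lambda\geq1$, put
$$\gamma=\min(1,\Lambda/\Phi),\qquad w=|(1-\gamma)\hat f_1|=(\Phi-\Lambda)_+.$$
Both $\gamma$ and $w$ are $1$-Lipschitz functions of $\Phi^2$. By Lemma~\ref{lift}(3), their Lipschitz norms are $e^{O(n)}$, \emph{independently of $D_2$}. We take $D_1$ so large that $\|w\|_\Lip\leq e^{D_1n}$. Then (B$_n$) gives
$$\|Q^n((1-\gamma)\hat f_1)\|_2\leq\|Q^nw\|_2\leq(2C_0+1)\delta^2+\int w\varphi_n\,dm.$$
Now $\|w\|_1\leq4C_0^2/\Lambda$. Comparing $\varphi_n$ with $\varphi_k$ by means of (A$_n$), we find
$$\int w\varphi_n\,dm\ll C_1k^{-3}+e^{ck}/\Lambda\qquad(1\leq k\leq n).$$
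Choose $k$ and then $\Lambda$, independently of $n$ and $j$, so that the integral is at most $\delta^2$. Thus
\begin{equation}\label{peak}
\|Q^n((1-\gamma)\hat f_1)\|_2\leq(2C_0+2)\delta^2.
\end{equation}

\smallskip\noindent\underline{C}. \emph{The bounded part.} Let $v_i=Q^i(\gamma\hat f_1)/\Lambda$. These functions are equivariant, and $|v_i|\leq1$. The numbers $\alpha_i=\int|v_i|^2\varphi_{n-i}\,dm$, for $0\leq i\leq n$, lie in $[0,1]$, and
$$\alpha_i-\alpha_{i+1}=\int\big(Q|v_i|^2-|Qv_i|^2\big)\varphi_{n-i-1}\,dm\geq0.$$
Choose $i<n$ with $\alpha_i-\alpha_{i+1}\leq1/n$, and write $v=v_i$ and $\varphi=\varphi_{n-i-1}$. Let $\epsilon=\delta^4/(3\Lambda^2)$. We will show that $\alpha_i\leq3\epsilon$ when $n$ and $j$ are large. Since $\|v_n\|_2^2=\alpha_n\leq\alpha_i$, this gives
\begin{equation}\label{bounded}
\|Q^n(\gamma\hat f_1)\|_2\leq\delta^2.
\end{equation}

We first pass to a compact subset of $L$, using three cutoff functions independent of $n$, $j$ and $f$.

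Let $\omega:L\to[0,1]$ be continuous and compactly supported, with $\mu_\infty(\omega)>1-\epsilon$, and put $\rho_j=\omega\mu_j/\mu_j(\omega)$. These measures converge weakly to an $H$-continuous measure, and $\mu_j\geq(1-\epsilon)\rho_j$ for large $j$.

By (A$_n$), $\|\varphi\|_2\leq3C_1$. The map $x\mapsto xo$ is a submersion from $L$ onto an open set of full measure. So there is a smooth compactly supported $b\geq0$ on $L$ such that the image of $b\,dx$ is $b_1m$, with $b_1\leq1$ and $\|1-b_1\|_2\leq\epsilon/(3C_1)$. Put $\eta(x)=b(x)\varphi(xo)$. Comparing $\varphi$ with $\varphi_{\min(k,n-i-1)}$, we get
$$\|\eta(\cdot\,h)-\eta\|_1\ll_bC_1k^{-3}+e^{ck}d(h,1)\qquad\text{for all }k\geq1.$$
Taking $k$ close to $|\log d(h,1)|/(2c)$ shows that $\eta$ satisfies \eqref{eta}, with $C_*$ independent of $n$, $j$ and $f$.

Finally, let $\omega':L\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $(\supp\omega)(\supp b)$. Put $\tilde v=\omega'v|_L$.

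For the measure $\rho_j$ and the weight $\eta$, we then have
$$\cM(\tilde v)\geq\alpha_i-2\epsilon,\qquad\cE(\tilde v)\leq(1-\epsilon)^{-2}(\alpha_i-\alpha_{i+1})\leq4/n.$$
The operator $Q^i$ multiplies the Lipschitz constant for left translations by at most $\int\|g\|\,d\mu^{*i}\leq e^{O(n)}$. By Lemma~\ref{lift}(4) and the bound on $\gamma$, we get $\|\nabla\tilde v\|_2\leq R:=e^{CD_2n}$ for large $n$, where $C$ is a constant. In particular $\cE(\tilde v)\log R\leq4CD_2$.

Apply Proposition~\ref{poincare} with $\epsilon/(1+4CD_2)$ in place of $\epsilon$. It provides $\theta$ and $\kappa$, independent of $n$, $j$ and $f$. If $\|Q_\theta\tilde v\|_2\leq\kappa$, it gives $\cM(\tilde v)\leq\epsilon$ for large $n$ and $j$, and hence $\alpha_i\leq3\epsilon$.

\smallskip\noindent\underline{D}. \emph{The function $\tilde v$ oscillates.} It remains to check that $\|Q_\theta\tilde v\|_2\leq\kappa$. The function
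$$Q_\theta\tilde v(x)=\frac1\Lambda\iint\omega'(hx)\,(\gamma\hat f_1)(ghx)\,d\theta(h)\,d\mu^{*i}(g)$$
is supported in a fixed compact subset of $L$. By \eqref{tail}, applied to a constant function, the elements $g\notin G_{cn}$ contribute at most $e^{-n}$. For $g\in G_{cn}$, the inner integral evaluated at $(p,\xi)$ is
\begin{equation}\label{inner}
\int\omega'(hx)\,\gamma(ghxo)\,\chi(ghxp)\,f_1(ghxp\xi)\,d\theta(h).
\end{equation}
For large $n$ it vanishes unless $p\in P\cap G_{2cn}F'$, a set of measure $e^{O(n)}$.

For such $p$ and for $\xi\in\supp m'$, the point $y=xp\xi$ lies in a fixed compact subset of $Ho$, by \eqref{X0}. The maps $h\mapsto hy$ therefore form a compact family of submersions from $H$ to $X$. The factor in front of $f_1$ in \eqref{inner} has Lipschitz norm $O(e^{O(n)})$ in $h$. Push this factor times $\theta$ forward by $h\mapsto hy$, and then by $g$. We obtain a density on $X$ of Lipschitz norm $O(e^{O(n)})$. By \eqref{osc},
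$$|Q_\theta\tilde v(x)|\ll e^{-n}+e^{O(n)-c_1n}.$$
The multiplicative constant depends on $\theta$ and $\omega'$, but the constant in the exponent does not. We fix $c_1$ larger than the latter. Then $\|Q_\theta\tilde v\|_2\leq\kappa$ for large $n$, and \eqref{bounded} is proved.

\smallskip
Lemma~\ref{lift}(2), together with \eqref{low}, \eqref{peak} and \eqref{bounded}, now gives for large $n$
$$\|\Pi Q^nf\|_2\leq(2C_0+5)\delta^2+2e^{-n}\leq\delta.\qedhere$$
\end{proof}

\section{Square-integrable densities}\label{sec:densities}

\subsection{The stability theorem}

All the results of the introduction follow from the next statement.

\begin{theorem}\label{stable}
In setting (F) or (S), let $\mu_j$ be probability measures on $L$ satisfying \eqref{hyp}, and assume that
\begin{equation}\label{mixing}
\|\Pi Q_{\mu_\infty}^n\|_{L^2\to L^2}\to0\qquad(n\to\infty).
\end{equation}
There is a constant $C$ such that, for all large $j$, the density $\varphi_{j,n}$ of $\mu_j^{*n}*m$ converges in $L^2(m)$ to a stationary density $\varphi^{(j)}$, with
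$$\|\varphi_{j,n}-\varphi^{(j)}\|_2\leq Cn^{-3}\qquad(n\geq1).$$
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:step}. Since $Q1=1$, we have $\Pi Q^{n+n'}=\Pi Q^n\Pi Q^{n'}$. The functions $u_i=\varphi_{i+1}-\varphi_i$ have mean zero, and satisfy $u_{i+n}=T^nu_i$ and $\|u_i\|_\Lip\leq2e^{c(i+1)}$.

For the measure $\mu_\infty$, the convergence in \eqref{mixing} is exponential, by submultiplicativity. By duality, $\|u_i\|_2$ then decays exponentially. Choose $C_1\geq1$ such that $\|u_i\|_2\leq\frac12C_1(i+1)^{-4}$ for $\mu_\infty$ and all $i$. Apply Proposition~\ref{step} with this $C_1$ and with $D_2=2D_1+4c+2$. Fix a large $n_0\geq n_*$ with $\|\Pi Q_{\mu_\infty}^{n_0}\|\leq\delta^2$.

For each fixed $i$, we have $\mu_j^{*i}\to\mu_\infty^{*i}$ weakly, with bounded moments. Hence $\varphi_{j,i}$ converges uniformly as $j\to\infty$, and $Q_{\mu_j}^i\to Q_{\mu_\infty}^i$ in the operator norm from Lipschitz functions to $L^2$. So (A$_{2n_0}$) and (B$_{n_0}$) hold for all large $j$. Fix such a $j\geq j_*$.

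We show by induction that (A$_{2n}$) and (B$_n$) hold for all $n=2^kn_0$. If they hold for $n$, then Proposition~\ref{step} gives (C$_n$). Applying (C$_n$) twice,
$$\|\Pi Q^{2n}f\|_2\leq\delta\|\Pi Q^nf\|_{[D_2n]}\leq\delta^2\|f\|_{[D_2n]}+2\delta e^{(c-D_2)n}\|f\|_\Lip\leq\delta^2\|f\|_{[2D_1n]},$$
which is (B$_{2n}$). Next, for $2n\leq i<4n$, (C$_n$) gives
$$\|u_i\|_2^2=\langle u_{i-n},\Pi Q^nu_i\rangle\leq\delta\|u_{i-n}\|_2\big(\|u_i\|_2+e^{-n}\big).$$
So $\|u_i\|_2\leq\max\{e^{-n},2\delta\|u_{i-n}\|_2\}$. We have $i-n+1\geq(i+1)/2$, $32\delta\leq1$ and $e^{-n}\leq(4n)^{-4}$. An induction on $i$ now gives (A$_{4n}$).

Thus $\|u_i\|_2\leq C_1(i+1)^{-4}$ for all $i$, and the theorem follows by summation.
\end{proof}

\subsection{Furstenberg measures}

We use a classical fact due to Furstenberg, Guivarc'h--Raugi and Gol'dsheid--Margulis; see \cite{BQ1}. If the support of $\mu$ generates a Zariski dense subgroup of $G$, then $\mu$ has a unique stationary probability measure $\nu$ on $X$, and $\mu^{*n}*\delta_x\to\nu$ weakly for every $x\in X$.

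\begin{lemma}\label{ac}
In setting (F), let $\mu_j\to\mu_\infty$ weakly, with each moment of $\|g\|$ bounded uniformly in $j$. If $\mu_\infty$ is absolutely continuous, then Theorem~\ref{stable} applies, and $\mu_j$ has a unique stationary probability measure for large $j$.
\end{lemma}

\begin{proof}
Translation is continuous in $L^1(G)$, so $\mu_\infty$ is $H$-continuous. Approximating its density by continuous compactly supported functions shows that $Q_{\mu_\infty}$ is a norm limit of operators with bounded kernel. So $S=\Pi Q_{\mu_\infty}$ is compact on $L^2(m)$.

By the fact just recalled, $S^nf\to0$ in $L^2$ for continuous $f$. The spectral projection of $S$ for the eigenvalues of modulus at least $1$ has finite rank, so it maps $C(X)$ onto its range. Hence $S^n\to0$ on that range, which must be zero. This proves \eqref{mixing}.

By \cite{BrG}, finitely many elements of a suitable neighborhood of the identity generate a dense subgroup of $G$ as soon as their logarithms generate $\g$. Since $\supp\mu_\infty$ generates $G$, such elements can be written as words in $\supp\mu_\infty$. The condition is open, so $\supp\mu_j$ generates a dense subgroup for large $j$.
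\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
There are a neighborhood $\mathcal U$ and a constant $C$ such that every $\mu\in\mathcal U$ has a unique stationary probability measure $\varphi_\mu m$, with $\|T^n1-\varphi_\mu\|_2\leq Cn^{-3}$ for all $n$. Otherwise we could choose $\mu_j\to\mu_\infty$ for which this fails with $C=j$, contradicting Lemma~\ref{ac}. For each $n$, the function $T^n1$ depends continuously on $\mu$. So does its uniform limit $\varphi_\mu$.
\end{proof}

We will use the following case of the central limit theorem of Stroock and Varadhan \cite{SV}. For a sequence of integers $n\to\infty$, let $Z_{n,1},\dots,Z_{n,n}$ be independent random elements of $\g$. Suppose that, uniformly in $k$ and for each $s\in[0,1]$,
\begin{equation}\label{array}
|Z_{n,k}|\ll n^{-1/2},\qquad\E Z_{n,k}=\frac{Z_0}n+o\Big(\frac1n\Big),\qquad\sum_{k\leq sn}\mathrm{Cov}(Z_{n,k})\to s\Sigma.
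\end{equation}
Then $e^{Z_{n,1}}\cdots e^{Z_{n,n}}$ converges in law to the position at time $1$ of the left-invariant diffusion with drift $Z_0$ and covariance $\Sigma$. By H\"ormander's theorem \cite{H}, this law is absolutely continuous if the range of $\Sigma$ generates $\g$. Moreover, all moments of the norm of the product are bounded, because $\E[(\Ad e^{Z_{n,k}})^{\otimes2q}]=1+O_q(1/n)$ for every $q\geq1$.

\begin{proof}[Proof of Corollary~\ref{small}]
Let $t_j\to0$, and let $\mu_j$ be the $\lfloor t_j^{-2}\rfloor$-th convolution power of the law of $e^{t_jZ}$. By the above, Lemma~\ref{ac} applies. A stationary measure for the law of $e^{t_jZ}$ is stationary for $\mu_j$, so it has a density in $L^2$ for large $j$. Since the sequence $t_j$ is arbitrary, the corollary follows.
\end{proof}

\subsection{Self-similar measures}

\begin{proof}[Proof of Theorem~\ref{selfsimilar}]
Take a sequence of systems as in the statement, with all ratios tending to $1$. It suffices to show that their self-similar measures eventually have a density in $L^2$. We omit the index of the sequence.

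Let $t=-\sum p_i\log r_i$, so that $t\to0$ and $\log r_i=O(t)$. We conjugate by a translation to put the fixed point of the contraction $x\mapsto\sum p_i(r_iU_ix+b_i)$ at the origin. Then $\sum p_ib_i=0$, and the $b_i$ do not all vanish. After conjugating by a dilation, we may assume $\sum p_i|b_i|^2=t$.

A product of $l$ independent maps of the system has the form $x\mapsto\rho_lW_lx+Y_l$, where $W_l$ is a random walk on $SO(d)$ and
$$Y_l=\sum_{s<l}\rho_sW_sb^{(s+1)}.$$
Here $b^{(s)}$ is the translation part of the $s$-th map. Let $n=\lfloor1/t\rfloor$. The ratio $\rho_n$ is bounded below, and $\max_{l\leq n}|\rho_l-e^{-lt}|\to0$ in probability. The sequence $Y_l$ is a martingale with increments $O(\sqrt t)$, so all moments of $Y_n$ are bounded.

Since $SO(d)$ has no nontrivial abelian quotient, the law of $W_l$ tends to the Haar measure, by the It\^o--Kawada theorem. By the ergodic theorem for $W_l$ and Schur's lemma, the conditional covariance of the martingale satisfies
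$$\sum_{l<n}\rho_l^2\,W_l\Big(\sum_ip_ib_ib_i^{\mathsf T}\Big)W_l^{\mathsf T}\longrightarrow\frac{1-e^{-2}}{2d}\,I\qquad\text{in probability}.$$
By the martingale central limit theorem, $Y_n$ tends in law to a nondegenerate isotropic Gaussian vector $Y$. The last $\lfloor\sqrt n\rfloor$ factors change $Y_n$ by $o(1)$ in quadratic mean, and make $W_n$ asymptotically Haar distributed conditionally on the earlier factors. So the law of the $n$-fold product converges, with bounded moments, to the law $\mu_\infty$ of
$$x\mapsto e^{-1}Wx+Y,$$
where $W$ is Haar distributed and independent of $Y$. This measure has a density on a coset of $H$, so \eqref{hyp} holds in setting (S).

We check \eqref{mixing}. Here $m$ is proportional to $(1+|x|^2)^{-d}dx$. Let $\|f\|_2\leq1$. Then
$$Q_{\mu_\infty}^lf(x)=\int f_l(e^{-l}Wx)\,dW,$$
where $f_l$ is the convolution of $f$ with an isotropic Gaussian whose variance is bounded above and below. Thus $\|f_l\|_2\ll1$, and $f_l$ and its gradient are bounded on the unit ball, uniformly in $l$. Since $d\geq3$,
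$$\int_{|x|\leq e^l}|f_l(e^{-l}Wx)-f_l(0)|^2\,dm\ll e^{-2l}\int|x|^2\,dm\ll e^{-2l}.$$
On $\{|y|>1\}$, the image of $m$ under $x\mapsto y=e^{-l}Wx$ is at most $O(e^{-dl})\,m$. So the integral over $\{|x|>e^l\}$ is $O(e^{-dl})$. Hence $\|\Pi Q^l_{\mu_\infty}\|\ll e^{-l}$.

Theorem~\ref{stable} now applies. The images of $m$ under the walk converge weakly to the self-similar measure, which therefore has a density in $L^2(m)$. As its support is compact in $\R^d$, the proof is complete.
\end{proof}

\subsection{The density of states}

\begin{proof}[Proof of Theorem~\ref{anderson}]
After enlarging $I$ slightly and shifting the energy, we may assume that $\E V_k=0$, and it is enough to treat the interior of $I$. Let $G=SL_2(\R)$ act on $X=\R\cup\{\infty\}$, and let $\mu_{E,\lambda}$ be the law of
$$g_k=\begin{pmatrix}E-\lambda V_k&-1\\1&0\end{pmatrix}:\ x\longmapsto E-\lambda V_k-\frac1x.$$
The group generated by its support contains nontrivial upper and lower unipotent matrices, so it is Zariski dense. Let $\nu_E$ be the stationary measure.

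\smallskip\noindent\underline{A}. \emph{For small $\lambda$, the density of $\nu_E$ lies in $L^2(m)$ and depends continuously on $E\in I$.} Consider any sequence of parameters with $\lambda\to0$ and $E=2\cos\vartheta\in I$, and let $n=\lfloor\lambda^{-2}\rfloor$. We claim that, along a subsequence, the measures $\mu_{E,\lambda}^{*n}$ satisfy the hypotheses of Lemma~\ref{ac}.

We may assume that $E$ converges. After a conjugation depending continuously on $E$, we have $g_k=e^{\lambda V_kZ_E}e^{\vartheta J}$, where $Z_E\neq0$ is nilpotent and $e^{\vartheta J}$ is the rotation by $\vartheta$. Then
$$g_1\cdots g_n=\Big(\prod_{k=1}^n\exp\big(\lambda V_k\Ad(e^{(k-1)\vartheta J})Z_E\big)\Big)e^{n\vartheta J},$$
and we may assume that the last factor converges. We can write
$$\Ad(e^{\phi J})Z_E=Y_0+\cos(2\phi)Y_1+\sin(2\phi)Y_2,$$
where $(Y_0,Y_1,Y_2)$ is a basis of $\g$. There are two cases.

If $n|\vartheta-\pi/2|\to\infty$, the averages of $e^{2ik\vartheta}$ and $e^{4ik\vartheta}$ over $k\leq sn$ tend to $0$ for each $s>0$. So \eqref{array} holds with $\Sigma$ nondegenerate.

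Otherwise we may assume that $n(\vartheta-\pi/2)$ has a finite limit $\beta$. We then absorb $e^{(\vartheta-\pi/2)J}$ into the factor $e^{\lambda V_kZ_E}$, and repeat the computation with $\pi/2$ in place of $\vartheta$. Now \eqref{array} holds with $Z_0=\beta J$. The range of $\Sigma$ is spanned by two nonproportional nilpotent elements, and these generate $\g$. This proves the claim.

Arguing by contradiction as for Theorem~\ref{main}, we obtain $\lambda_0$ and $C$ with the following property. For $\lambda<\lambda_0$, $E\in I$ and $l\geq1$, the densities of $\nu_E$ and of $\mu_{E,\lambda}^{*nl}*m$ differ by at most $Cl^{-3}$ in $L^2(m)$. The second density is continuous in $E$, so the first is too.

\smallskip\noindent\underline{B}. \emph{A formula for the increments of $\cN_\lambda$.} Fix $\lambda<\lambda_0$. Let $q_E$ be the Lebesgue density of $\nu_E$ on $\R$, and $\check q_E$ that of its image under $x\mapsto1/x$. The measure $m=\frac{dx}{\pi(1+x^2)}$ is invariant under this map. By Step~A, both $q_E$ and $\check q_E$ are continuous functions of $E$ with values in $L^2(\R)$.

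Let $E<E'$ in $I$, and let $N$ be large. For $0\leq k\leq N$, let $M_k$ be the $N\times N$ tridiagonal matrix with off-diagonal entries $-1$, whose $i$-th diagonal entry is $E'-\lambda V_i$ for $i\leq k$ and $E-\lambda V_i$ for $i>k$. Let $n_+(M_k)$ be its number of positive eigenvalues. By the definition and continuity of $\cN_\lambda$,
$$\cN_\lambda(E')-\cN_\lambda(E)=\lim_{N\to\infty}\frac1N\sum_{k=1}^N\E\big[n_+(M_k)-n_+(M_{k-1})\big].$$
Put $x=g_{k-1}\cdots g_1\infty$, computed at energy $E'$, and $y=g_k\cdots g_N\infty$, computed at energy $E$. These points are independent. Their joint law tends to $\nu_{E'}\otimes\nu_E$ as $k$ and $N-k$ tend to infinity.

If $x\neq0$ and $y\neq\infty$, the matrix obtained by deleting the $k$-th row and column is invertible. Its Schur complement is $y-1/x$ in $M_{k-1}$, and $y-1/x+E'-E$ in $M_k$. So $n_+(M_k)-n_+(M_{k-1})$ is the indicator of the event $0\leq1/x-y<E'-E$. Since $\nu_{E'}\otimes\nu_E$ is absolutely continuous, we obtain
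$$\cN_\lambda(E')-\cN_\lambda(E)=\int_0^{E'-E}\!\!\int_\R q_E(y)\,\check q_{E'}(y+s)\,dy\,ds.$$
The inner integral is jointly continuous in $(E,E',s)$. Therefore $\cN_\lambda$ is differentiable, and its derivative $\cN_\lambda'(E)=\int q_E\,\check q_E$ is continuous.
\end{proof}

\end{document}
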